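\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\ep{\epsilon}
\def\pa{\partial}
\def\les{\lesssim}
\def\ga{\gamma}
\def\om{\omega}
\def\la{\lambda}
\def\R{\mathbb{R}}
\def\HH{\mathbf{H}}
\def\bg{\mathbf{g}}
\def\bh{\mathbf{h}}
\def\bk{\mathbf{k}}
\def\bL{\mathbf{L}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\jx{\langle x\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{Def}{Definition}

\begin{document}

\title{The geodesic hypothesis for self-gravitating solitons of fixed amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

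\begin{abstract}
We prove the geodesic hypothesis for solitons of the Einstein--Klein--Gordon system whose self-gravity does not fade as they shrink. Let $\ep$ be the size of the soliton and $\delta$ its amplitude, so that its ratio of mass to radius is of order $\delta^2$. S.~Yang showed that the soliton follows a timelike geodesic of a given vacuum spacetime, for any given time, if $\delta\le\ep_0\ep$. We replace this condition by $\delta\le\delta_0$, with $\delta_0$ independent of $\ep$, and the errors remain $O(\ep)$. We also treat amplitudes that are not small: the conclusion holds for every static, spherically symmetric boson star that is stable in the sense of the energy criterion. Both results apply to open sets of $H^3$ data without symmetry.
\end{abstract}

\section{Introduction}

The geodesic hypothesis asserts that a small body on which only gravity acts travels along a timelike geodesic. Following Stuart \cite{St1,St2} and Yang \cite{Yang}, we model the body by a complex scalar field $\phi^\ep$ of size $\ep$ and amplitude $\delta$, coupled to the metric by
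\[
\Ric(g)=\langle d\phi^\ep,d\phi^\ep\rangle+\cV_{\ep,\delta}(\phi^\ep)g,\qquad \Box_g\phi^\ep=\cV'_{\ep,\delta}(\phi^\ep),\qquad \cV_{\ep,\delta}=\delta^2\ep^{-2}\cV(\cdot/\delta).
\]
Here $\langle a,b\rangle=\mathrm{Re}(a\bar b)$. Given coordinates $(s,y)$, put $(t,x)=(s,y)/\ep$ and $\phi=\phi^\ep/\delta$, and keep the components of the metric. The system becomes
\begin{equation}\label{EKG}
\Ric(g)=S:=\delta^2\big(\langle d\phi,d\phi\rangle+\cV(\phi)g\big),\qquad \Box_g\phi=\cV'(\phi).
\end{equation}
We assume that $\cV=\frac{m^2}2|\phi|^2+\cW(\phi)$ with $m>0$, where $\cW$ depends only on $|\phi|$, has locally Lipschitz second derivatives on $\mathbb C=\R^2$, and is $O(|\phi|^3)$ at $0$. The main example, together with its range of stable frequencies $\om$, is that of \cite{Yang}:
\begin{equation}\label{power}
\cW=-\frac{|\phi|^{p+1}}{p+1},\qquad 2\le p<\frac73,\qquad \frac{p-1}{6-2p}<\frac{\om^2}{m^2}<1.
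\end{equation}

The background is a smooth vacuum metric $h$ on $[0,T]\times\R^3$ such that, for some $c,\kappa>0$,
\begin{equation}\label{back}
|h|+|h^{-1}|\le C,\qquad h^{00},\,h_{00}\le-c,\qquad |\pa_{s,y}^\alpha h|\le C_\alpha\langle y\rangle^{-|\alpha|-\kappa}\quad(|\alpha|\ge1).
\end{equation}
The geodesic is the axis $y=0$, and the coordinates are of Fermi type along it:
\begin{equation}\label{fermi}
h(s,0)=\eta_u:=-(ds-u\cdot dy)^2+dy^2,\qquad \pa_{s,y}h(s,0)=0,\qquad |u|<1.
\end{equation}
The constant $|u|$ is the speed of the geodesic relative to the slices. By Lemma \ref{lemfermi}, such coordinates exist along any timelike geodesic of an asymptotically flat slab.

We write $g=-N^2dt^2+\ga_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)$. Let $n$ be the future unit normal, $K=-\frac12\mathcal L_n\ga$ and $\tau=\tr K$. Our variables are
\[
\cN=(N,\beta),\quad q=(\ga,\cN),\quad \pi^{ij}=-\tfrac12\sqrt\ga(K^{ij}-\tau\ga^{ij}),\quad \bg=(q,\pi),\quad P=\sqrt\ga\,n\phi .
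\]
Bold letters always denote the variables $(q,\pi)$ of a metric, or their linearizations. For such a collection $\mathbf a$, we obtain $\mathbf a^\ep$ by evaluating it at $(\ep t,\ep x)$ and multiplying its $\pi$ component by $\ep$. The symbol $\pa$ denotes the spatial gradient. We let $X^j$ be the completion of the test functions under
\[
\|U\|_{X^j}=\|\pa U_q\|_{H^j}+\|U_\pi\|_{H^j}+\|U_\phi\|_{H^{j+1}}+\|U_P\|_{H^j}.
\]

When $\delta$ does not tend to zero, the body must be modelled on a \emph{star}, that is, a static solution $(g_*,e^{i\om t}\phi_*)$ of the coupled system \eqref{EKG}. Stars and their stability are defined in Section 2. For \eqref{power} and small $\delta$, Proposition \ref{propstar} gives a stable star close to the soliton of flat space. If $M$ is the mass of the star, the approximate metric with center $\xi$ is
\[
\bg_\xi(t,x)=\bh^\ep(t,x)+\big(\bg_*-\boldsymbol\eta_u+\ep M\,J\bk^\ep\big)(t,x-\xi).
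\]
Here $J$ is a fixed mollifier in $x$, and $\bk$ is the linearized field of a unit point mass on the geodesic, less its Coulomb part (Lemma \ref{lempoint}). We consider initial data that satisfy the constraint equations and
\begin{equation}\label{data}
\delta^{-1}\big\|(\ga,\pi)-(\ga_\xi,\pi_\xi)|_{t=0,\,\xi=0}\big\|_{X^2}+\|\phi-\phi_*\|_{H^3}+\|P-P_*\|_{H^2}\le C_0\ep .
\end{equation}

\begin{thm}\label{thm1}
Assume \eqref{power}, \eqref{back} and \eqref{fermi}, and take the stars of Proposition \ref{propstar}. For every $C_0>0$ there are $\delta_0,\ep_0,C>0$ with the following property. If $0<\delta\le\delta_0$ and $0<\ep\le\ep_0$, then all data satisfying the constraints and \eqref{data} have a development $([0,T/\ep]\times\R^3,g,\phi)$ solving \eqref{EKG}. Moreover there are $C^1$ functions $\xi(t),\theta(t)$ such that, for all $t\in[0,T/\ep]$:
\begin{itemize}
\item[(1)] the metric is close to the background with the star inserted at $\xi(t)$,
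\[
\|\bg-\bg_{\xi(t)}\|_{X^2}+\|\pa_t(\bg-\bg_{\xi(t)})\|_{X^1}\le C\delta\ep;
\]
\item[(2)] the body keeps its shape,
\[
\big\|(\phi,P)-e^{i(\om t+\theta(t))}(\phi_*,P_*)(\cdot-\xi(t))\big\|_{H^3\times H^2}\le C\ep;
\]
\item[(3)] its center, which is $y=\ep\xi(s/\ep)$ in the original coordinates, follows the geodesic,
\[
\ep|\xi(t)|+|\dot\xi(t)|+|\dot\theta(t)|\le C\ep .
\]
\end{itemize}
\end{thm}

\begin{thm}\label{thm2}
Let $\cV$ be any potential of the above class and let $\delta>0$ be arbitrary. Fix a stable star, and assume \eqref{back} and \eqref{fermi} with $u=0$. Then there are $C_0,\ep_0,C>0$ such that the conclusions of Theorem \ref{thm1} hold for $0<\ep\le\ep_0$ and all data satisfying the constraints and \eqref{data}.
\end{thm}

\begin{remark}
The data in both theorems contain a nonempty open subset of the solutions of the constraints. This is shown in Theorem \ref{thmdata}.
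\end{remark}

\begin{remark}
Theorem \ref{thm2} applies to the stars of Proposition \ref{propstar}. For \eqref{power} it therefore covers a range $\delta\le\delta_1(m,p,\om)$ that depends on none of $\ep$, $h$ and $T$. For other stars, stability is a hypothesis that we do not verify.
\end{remark}

\begin{remark}
We take $h$ smooth and asymptotically flat, whereas \cite{Yang} asks for a $C^4$ metric with slower decay. The data are posed on the initial slice of the Fermi coordinates. In Theorem \ref{thm2} the constant $C_0$ is small, and we do not know whether this is necessary. Like \cite{Yang}, we do not treat $p<2$.
\end{remark}

Stuart \cite{St2} proved geodesic motion for a short time when $\delta\le\ep^{7/4}$. Yang \cite{Yang} reached any given time and the range $\delta\le\ep_0\ep$. In that range $\bg_\xi-\bh^\ep=O(\delta^2)=O(\delta\ep)$, so his condition on the data implies \eqref{data}, and the field of the body can be dropped from (1). In our range this field cannot be dropped. For fixed $\delta$, the metric differs from $h$ by an amount of order one inside the body, and the curvature there is of order $\ep^{-2}$ in the original units.

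A mass proportional to the size is the scaling of Gralla and Wald \cite{GW}. They assume that a suitable family of solutions exists, as do Ehlers and Geroch \cite{EG} in a weaker field regime. Hintz \cite{H1,H3} constructed such families in vacuum, with a small Kerr black hole as the body, starting from formal solutions to all orders in $\ep$. Our bodies are made of matter, and the data only have to be prepared up to an error of order $\ep$. For the electromagnetic analogue, Miao, Yang and Yu \cite{MYY} allow an amplitude independent of the size, but their rescaled coupling constant $\delta^2\ep^2$ still tends to zero.

Several ingredients are known. The use of Fermi coordinates, and the idea of commuting with the vector field along which the soliton moves, are taken from \cite{Yang}. Modulation goes back to \cite{We} and, for this model, to \cite{St1}. The energy criterion is that of \cite{GSS}, and for the second variation of the gravitational Hamiltonian we refer to \cite{BD,HW}. Our gauge is a variant of that of Andersson and Moncrief \cite{AM}.

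Section 2 introduces the stars and the Hamiltonian, and Section 3 outlines the argument. In Section 4 we construct the coordinates and the approximate solution. In Section 5 we fix the gauge and solve the reduced equations locally. Section 6 contains the energy estimates, from which the theorems are deduced in Section 7. Section 8 treats the constraint equations and does not use Sections 5--7.

\section{Preliminaries and Stable Stars}

We prove the two theorems together, and call their settings Case 1 and Case 2. Constants implicit in $\les$ are independent of $\ep$ and $C_0$, and in Case 1 also of $\delta$. The symbol $o(1)$ refers to the limit $(\ep,\delta)\to0$ in Case 1 and to $\ep\to0$ in Case 2. All statements from Section 2.2 on are made for parameters sufficiently near this limit.

Write $X=X^0$ and $\|\cdot\|=\|\cdot\|_X$. For $U\in X$ put
\[
U_G=(U_q,U_\pi),\qquad U_z=(U_\ga,U_\pi,U_\phi,U_P),
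\]
\[
DU=(\pa U_q,U_\pi,U_\phi,\pa U_\phi,U_P),\qquad |U|_1=|DU|+\jx^{-1}|U_q|.
\]
The inequalities of Hardy and Sobolev give
\begin{equation}\label{sob}
\||U|_1\|_{L^2}+\|U_q\|_{L^6}\les\|U\|,\qquad \|(U_q,U_\phi)\|_{L^\infty}+\|DU\|_{L^3}\les\|U\|^{1/2}\|\pa U\|^{1/2}.
\end{equation}
The dual of $\dot H^1\subset L^6$ is denoted by $\dot H^{-1}$. A bounded function with gradient in $L^3$ is a multiplier on both spaces.

\subsection{Stars}

Let $\Upsilon=|x|^{-1}(2dt^2+3dx^2-(d|x|)^2)$. This is the derivative at $M=0$ of the Schwarzschild metric in spatially harmonic coordinates, in which $|x|=r-\frac32M$. It solves the linearized vacuum equations for $x\ne0$.

\begin{Def}
A star is a smooth, spherically symmetric solution $g_*=-N_*^2dt^2+\ga_*$, $\phi=e^{i\om t}f$ of \eqref{EKG} on $\R^{1+3}$. Here $N_*>0$, $\ga_*$ and the real function $f\not\equiv0$ are independent of $t$, $0<|\om|<m$, and $\Delta_{\ga_*}x^i=0$. We require, for some $M$ and all $\alpha$,
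\begin{equation}\label{decay}
\begin{gathered}
|\pa^\alpha f|\le C_\alpha e^{-c|x|},\qquad |\pa^\alpha(g_*-\eta_0)|\le C_\alpha\delta^2\jx^{-1-|\alpha|},\\
|\pa^\alpha(g_*-\eta_0-M\Upsilon)|\le C_\alpha\delta^2|x|^{-2-|\alpha|}\quad\text{for }|x|\ge1.
\end{gathered}
\end{equation}
\end{Def}

If $u\neq0$, we pull back the star and $\Upsilon$ by $t\mapsto t-u\cdot x$ and keep their names. Thus $\phi_*=e^{-i\om u\cdot x}f$. In all cases $q_*$ is an even function of $x$ and $(\pa q_*,\pi_*)$ is odd.

For \eqref{power}, let $f_\om$ be the positive radial $H^1$ solution of $\Delta f=(m^2-\om^2)f-f^p$, and put
\[
L_-=-\Delta+m^2-\om^2-f_\om^{p-1},\qquad L_+=L_--(p-1)f_\om^{p-1}.
\]
We use the following facts from \cite{BL,Kw,We}. The function $f_\om$ exists and decays exponentially. The operator $L_-$ is nonnegative, with kernel spanned by $f_\om$. The operator $L_+$ has exactly one negative direction, and its kernel is spanned by the $\pa_jf_\om$. By scaling, $\|f_\om\|_{L^2}^2$ is proportional to $(m^2-\om^2)^{\frac2{p-1}-\frac32}$, so \eqref{power} gives
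\begin{equation}\label{slope}
\frac d{d\om}\big(\om\|f_\om\|_{L^2}^2\big)<0.
\end{equation}

\begin{prop}\label{propstar}
Assume \eqref{power}. There is $\delta_1(m,p,\om)>0$ such that for $0<\delta\le\delta_1$ there is a star of frequency $\om$ with $\|f-f_\om\|_{H^3}\les\delta$, and with constants in \eqref{decay} independent of $\delta$. It is stable in the sense of Definition \ref{defstable} below.
\end{prop}

\begin{proof}
We use the familiar continuation from zero coupling, see \cite{Bi}. For the metric $-\mathsf Ae^{2\mathsf a}dt^2+\mathsf A^{-1}dr^2+r^2d\Omega^2$ the equations are
\begin{gather*}
\mathsf A=1-\frac{\delta^2}r\int_0^r\Big(\frac{\mathsf Af'^2}2+\frac{\om^2f^2}{2\mathsf Ae^{2\mathsf a}}+\cV(f)\Big)r^2dr,\qquad
\mathsf a=-\frac{\delta^2}2\int_r^\infty\Big(f'^2+\frac{\om^2f^2}{\mathsf A^2e^{2\mathsf a}}\Big)r\,dr,\\
\mathsf Af''+\Big(\frac{1+\mathsf A}r-\delta^2r\cV(f)\Big)f'+\frac{\om^2f}{\mathsf Ae^{2\mathsf a}}=\cV'(f).
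\end{gather*}
The angular Einstein equation follows from the Bianchi identity. For radial $f\in H^2(\R^3)$ we have $f'',f'/r\in L^2(\R^3)$ and $rf\in L^\infty$. The three equations therefore define a $C^1$ map of $(\delta^2,\mathsf A,\mathsf a,f)\in\R\times C_b\times C_b\times H^2_{\rm rad}$ into $C_b\times C_b\times L^2_{\rm rad}$ near $(0,1,0,f_\om)$. Its derivative in $(\mathsf A,\mathsf a,f)$ is triangular, with diagonal $(1,1,-L_+)$, and is invertible. The implicit function theorem gives a solution at distance $O(\delta^2)$.

On a large fixed ball $f>0$ by uniform convergence. Outside it, the maximum principle gives $0<f\le Ce^{-cr}$, and Harnack's inequality then gives $|f'|\les f$. The derivative terms of the last equation equal $r^{-2}e^{-\mathsf a}(r^2e^{\mathsf a}\mathsf Af')'$. Thus $e^{\mathsf a}\mathsf Af'/r$, like $(1-\mathsf A)/r^2$, is a weighted average over $[0,r]$, and induction shows that $f,\mathsf A,\mathsf a$ are smooth in $r^2$. Differentiating the equations gives uniform exponential decay of all derivatives of $f$. Hence $\mathsf A-1+2M/r$ and $\mathsf a$ are $O(\delta^2e^{-cr})$ for $r\ge1$, with all derivatives, and $M=O(\delta^2)$.

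Take functions equal to $x^i$ near $r=0$ and to $(r-\frac32M)x^i/r$ for large $r$. Their Laplacians are $O(\delta^2e^{-cr})$. The $\dot H^1$ corrections that make them harmonic have the form $\psi(r)x^i/r$, are $O(\delta^2)$ with all derivatives, and decay like $\delta^2r^{-2}$ by the radial equation. In these coordinates \eqref{decay} holds. The $H^3$ bound follows by interpolation. Stability is proved after Proposition \ref{propcoer}.
\end{proof}

\subsection{The Hamiltonian}

Fix a cutoff $0\le\chi(y)\le1$ that equals $1$ near $0$ and has compact support in the region where $-h_{00}>\om^2/m^2$ for all $s$. We divide $(\phi,P)$ by $e^{i\om t\chi(\ep x)}$, and put $A=\om t\,\pa(\chi(\ep x))$ and $\pa_A=\pa+iA$. Note that $A$ is a smooth function of $(\ep t,\ep x)$ and vanishes near the axis. The ADM densities are
\begin{align*}
\mathcal H_G&=\frac{2N}{\sqrt\ga}\Big(|\pi|^2-\frac12(\tr\pi)^2\Big)-\frac12N\sqrt\ga\,\mathrm{Scal}(\ga)+\pi^{ij}(\mathcal L_\beta\ga)_{ij},\\
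\mathcal H_M&=\frac{N|P|^2}{2\sqrt\ga}+N\sqrt\ga\Big(\frac12|\pa_A\phi|_\ga^2+\cV(\phi)\Big)+\langle P,\beta\cdot\pa_A\phi-i\om\chi\phi\rangle .
\end{align*}
We remove the second derivatives from $\mathcal H_G$ by dropping a divergence. It is then a quadratic form in $D\bg=(\pa q,\pi)$, with coefficients smooth in $q$.

Let $\bh,A,\chi$ stand for $\bh^\ep,A,\chi(\ep\,\cdot)$ evaluated at $(t,x+\xi)$. For $Y=(Y_G,\phi,P)$ and $\bg=\bh+\delta Y_G$, define
\[
\HH(t,\xi;Y)=\int_{\R^3}\Big(\int_0^1(1-\varsigma)\,\mathcal H_G''(\bh+\varsigma\delta Y_G)[Y_G,Y_G]\,d\varsigma+\mathcal H_M(\bg,\phi,P)\Big)dx .
\]
Primes on $\HH$ are derivatives in $Y$. Define the antisymmetric operator $\cJ$ by
\[
\langle\cJ U,\tilde U\rangle=\int U_\ga\cdot\tilde U_\pi-U_\pi\cdot\tilde U_\ga+\langle U_\phi,\tilde U_P\rangle-\langle U_P,\tilde U_\phi\rangle .
\]
Let $\cT_a=\pa_a$ for $a=1,2,3$, and $\cT_4U=(0,-iU_\phi,-iU_P)$. After an integration by parts, each $\cJ\cT_a$ is a bounded symmetric form on $X$.

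Given curves $\xi(t)$ and $\theta(t)$, we pass to the moving frame: all fields are evaluated at $x+\xi(t)$, and $(\phi,P)$ is divided by $e^{i\theta(t)}$. With $\la=(\dot\xi,\dot\theta)$, the Hamiltonian form of \eqref{EKG}, less that of the vacuum equations for $h$, is
\begin{equation}\label{ham}
\cJ(\dot Y-\la\cdot\cT Y)=\HH'(t,\xi;Y).
\end{equation}
The functional $\HH$ is affine in $Y_\cN$. The $\cN$ components of \eqref{ham} are the constraints $\cC(Y_z)=0$, where $\cC=\pa\HH/\pa Y_\cN$. The charge $Q=\int\langle P,i\phi\rangle$ is conserved. Invariance under translations and phase rotations gives, with the convention $\pa_{\xi_4}=0$,
\begin{equation}\label{noether}
\langle\HH'(Y),\cT_aY\rangle=-\pa_{\xi_a}\HH(Y).
\end{equation}

Let $\HH_*$ be the same functional for $h=\eta_u$, $A=0$ and $\chi=1$. The star gives a critical point
\[
Y_*=\big(\delta^{-1}(\bg_*-\boldsymbol\eta_u),\phi_*,P_*\big)
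\]
of $\HH_*$, and $|Y_*|_1\les\jx^{-2}$. We call $(t,\xi,Y)$ \emph{admissible} if $0\le t\le T/\ep$, $|\xi|\le\ep^{-1/4}$ and $\|Y-Y_*\|_{X^2}\les\ep^{1/2}$. At each point one of $h-\eta_u$ and $g_*-\eta_u$ is $o(1)$. Hence for admissible arguments $\ga$ is uniformly Riemannian, $D\bg$ is bounded in $L^3\cap L^\infty$, and
\begin{equation}\label{timelike}
N-|\beta|_\ga\ge c,\qquad N^2-|\beta|_\ga^2-\om^2\chi^2/m^2\ge c-C\jx^{-1}.
\end{equation}

Third derivatives of $\cW$ will occur only as $\pa_t[\cW''(\phi)]$, which exists almost everywhere and is $O(|\dot\phi|)$. We write them as bounded coefficients $\cW'''$. Fourth derivatives of $\cW$ never occur.

\begin{lem}\label{lemmulti}
For admissible arguments and $l\ge2$,
\begin{equation}\label{multi}
|\pa_{t,\xi}^\alpha\HH^{(l)}(Y)[U_1,\dots,U_l]|\les\ep^{|\alpha|}\delta^{l-2}\|U_1\|\|U_2\|\prod_{j\ge3}\|U_j\|_{X^1},
\end{equation}
except that terms containing $\cW'''$ have one power of $\delta$ less. For $l=3$ and $\alpha=0$ that term is also bounded by $\|U_1\|\|U_2\|\|(U_3)_\phi\|_{L^2}$. If $|\alpha|\le1$ and $j+|\alpha|\ge1$, then
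\begin{equation}\label{slow}
|\pa_t^j\pa_\xi^\alpha\HH(Y)|+\|\pa_t^j\pa_\xi^\alpha\HH'(Y)\|_{X^*}\les\ep^{j+|\alpha|+1/2}.
\end{equation}
\end{lem}

\begin{proof}
Each term of the density is a bounded coefficient times two factors from $D\bh,DY,DU_j$, times undifferentiated factors $(U_j)_q$ or $(U_j)_\phi$. According as two, one or none of $U_1,U_2$ are among the first two factors, apply H\"older's inequality with exponents $(2,2)$, $(2,3,6)$ or $(3,3,6,6)$. Put the remaining factors in $L^\infty$ and use \eqref{sob}. Each $\pa_{t,\xi}$ falls on $\bh$, $A$ or $\chi$ and gives a factor $\ep$. The powers of $\delta$ come from $\bg=\bh+\delta Y_G$. This proves \eqref{multi}.

By \eqref{multi}, it suffices to prove \eqref{slow} at $Y_*$. Put $\hat\bh=(\bh_q,\jx D\bh,A,\chi)$, let $\hat\bh_*$ be its flat value, and let $\varrho=\min(1,\ep\jx+\ep|\xi|)$. By \eqref{back} and \eqref{fermi},
\begin{equation}\label{hhat}
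|\pa_t^j(\hat\bh-\hat\bh_*)|\les\ep^j\varrho^2,\qquad |\pa_t^j\pa_\xi\hat\bh|\les\ep^{j+1}\varrho .
\end{equation}
The densities of $\HH(Y_*)$ and $\langle\HH'(Y_*),U\rangle$ are $O(\jx^{-4})$ and $O(\jx^{-2}|U|_1)$, and so are their derivatives in $\hat\bh$. Finally $\|\varrho\jx^{-2}\|_{L^2}\les\ep^{1/2}$.
\end{proof}

\subsection{Stability}

The gauge quantities are $\cG(\bg)=(\tau,V^i)$, where $V^i=\Delta_\ga x^i$. We write $\cG'U$ for the derivative of $\cG$ at $\bg$ in the direction $U_G$.

\begin{Def}\label{defstable}
A star, taken with $u=0$, is stable if $\HH_*''(Y_*)[U,U]>0$ for all nonzero $U\in X$ with $U_\cN=0$ such that, with derivatives taken at the star,
\begin{equation}\label{lin}
\cC'U=0,\qquad Q'U=0,\qquad \cG'U=0,\qquad \langle U_\phi,\cT_a\phi_*\rangle_{L^2}=0\quad(a=1,\dots,4).
\end{equation}
\end{Def}

On solutions of the constraints, $\HH_*$ is $8\pi\delta^{-2}$ times the ADM energy, less $\om Q$. The last two conditions in \eqref{lin} fix the slicing, the coordinates, the position and the phase. So the definition asks that the second variation of the energy at fixed charge be positive modulo symmetries.

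The functional $\HH_*$ also makes sense at $\delta=0$, where gravity and matter decouple. For the matter part we have the following classical fact \cite{GSS}.

\begin{lem}\label{lemflat}
Assume \eqref{power}, $\delta=0$, $f=f_\om$ and $|u|<1$. Then $\HH_*''[U,U]>0$ for nonzero $U$ with $U_G=0$ that satisfy the second and fourth conditions of \eqref{lin}.
\end{lem}

\begin{proof}
Write $U_\phi=e^{-i\om u\cdot x}(v_1+iv_2)$. Completing the square in $U_P$ gives
\[
\HH_*''[U,U]=\frac N{\sqrt\ga}\Big\|U_P+\frac{\sqrt\ga}N(\beta\cdot\pa-i\om)U_\phi\Big\|_{L^2}^2+\langle L_+v_1,v_1\rangle+\langle L_-v_2,v_2\rangle .
\]
This form has index one, and its kernel is spanned by the $\cT_aY_*$. The vector $\zeta=\pa_\om Y_*$ satisfies $\HH_*''\zeta=Q'$. Since $Q(Y_*)=\om\|f_\om\|_{L^2}^2$, \eqref{slope} gives $\HH_*''[\zeta,\zeta]<0$. Hence the form is nonnegative on $\ker Q'$, which is the complement of $\zeta$ orthogonal for this form. Its null vectors there lie in the kernel, and the fourth condition excludes them.
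\end{proof}

\section{The main idea of the proof}

We must control the solution for a time $T/\ep$. In \cite{Yang} the metric and the scalar field are estimated in turn, each as a source for the other. At fixed $\delta$ such estimates lose a factor $e^{C\delta t}$. We use instead the Hamiltonian of the coupled system. The exchange of energy between the body and the gravitational field then cancels exactly, and the errors come from the slow variation of $h$.

The Hessian $\HH''$ is indefinite. In the gravitational sector its negative directions are controlled by the constraints and by $\cG$, so we prescribe $\cG$. This leads to elliptic equations for the lapse and shift, which need not be solvable on a general background. We therefore let the prescribed value of $\cG$ drift slowly, in proportion to the perturbation of the lapse and shift. The drift adds a mass term of size $\ep^2$ that makes the equations coercive, and it costs only $O(\ep)$ in the growth rate.

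The position and phase of the star enter \eqref{ham} as four further multipliers. The error that they cause in the energy is the force on the body. This force is $O(\ep^2)$ because the axis is a geodesic. The correction $\bk$ is needed because the field of the body, scattered by the curvature of $h$, has size $\delta\ep^{1/2}$ in $X$, which is larger than the error we claim.

For higher regularity we apply the same quadratic form to $\dot Y$ and $\ddot Y$. Spatial derivatives are then recovered from the equations, since $\pa_t$ is timelike. No decay estimate is used.

\section{Fermi Coordinate System and the Approximate Solution}

\begin{lem}\label{lemfermi}
Let $h$ be a smooth metric near $[0,T_0]\times\R^3$, with spacelike slices and $|\pa_{s,y}^\alpha(h-\eta_0)|\le C_\alpha\langle y\rangle^{-|\alpha|-\kappa}$ for all $\alpha$. Take a timelike geodesic of length $T$ from $s=0$ to $s=T_0$, and let $|u|<1$. Then there are coordinates satisfying \eqref{back} and \eqref{fermi} on a region that differs from the slab only near the two endpoints.
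\end{lem}

\begin{proof}
Let $\ell(s)$ be the proper time along the geodesic. For large $r$, the function
\[
s_1=\chi(y/r)\ell(s)+(1-\chi(y/r))Ts/T_0
\]
has timelike gradient. Let $(s',y')$ be Fermi normal coordinates along the geodesic \cite{MM}, and let $s_2=s'+u\cdot y'$. Then $s_2-s_1=O(|y'|)$. Choose a logarithmic cutoff $\chi_1(y')$, equal to $1$ near $0$, with small support and with $|y'||\pa\chi_1|$ small. The gradient of $s_3=s_1+\chi_1(s_2-s_1)$ is close to a convex combination of $ds_1$ and $ds_2$, so it is timelike.

By convexity there is a timelike vector field $\Theta$ with $\Theta s_3=1$ that equals $\pa_{s'}$ near the geodesic and $T_0T^{-1}\pa_s$ for large $|y|$. By the disc theorem, the suitably oriented chart $y'$ extends from a neighborhood of the endpoint to a global chart of $\{s_3=0\}$ that equals $y$ far out. Transport this chart along $\Theta$, and use $s_3$ as time. The change of coordinates is linear for large $|y|$, so \eqref{back} holds.
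\end{proof}

Let $\boldsymbol\Upsilon$ be the linearized variables $(q,\pi)$ of $\Upsilon$ at $\eta_u$.

\begin{lem}\label{lempoint}
There is $\bk\in C^4([0,T];X^1)$ with $\bk_q(s,0)=0$ such that $\boldsymbol\Upsilon+\bk$ solves the vacuum equations linearized at $h$ for $y\ne0$.
\end{lem}

\begin{proof}
Let $\mathcal Bk=\mathrm{div}_h(k-\frac12h\tr k)$. The linearized Ricci operator is $\Ric'k=\mathcal Pk+\frac12\mathcal L_{\mathcal Bk}h$, where $\mathcal P$ is $-\frac12\Box_h$ plus a curvature term. We have $\mathcal B\Ric'=0$ and $\mathcal B\mathcal L_Wh=\Box_hW$.

Put $\mathsf e=\Ric'(\chi\Upsilon)$ for $y\ne0$. By \eqref{fermi}, $\mathsf e$ and its $s$ derivatives are $O(|y|^{-1})$, so $\mathsf e\in C^\infty_sL^2$. The distribution $\mathcal B\mathsf e\in C_s^\infty H^{-1}$ is supported on the axis. Hence it vanishes.

The matrix $h^{ij}$ is positive definite because $\pa_s$ is timelike. Let $G\in C_s^\infty H^l$ have compact support and be smooth off the axis. Solve $\frac12h^{ij}\pa_i\pa_jk=G$ on a ball with Dirichlet data, and cut off the solution near the boundary. Then $k\in C^\infty_sH^{l+2}$, and $\mathcal Pk+G$ has the properties of $G$ with $l+1$ in place of $l$. Iterating, we find a compactly supported $k_1\in C^\infty_sH^2$ with $\mathcal Pk_1+\mathsf e\in C^\infty_sH^{10}$. Now $\Box_h\mathcal Bk_1=-2\mathcal B(\mathcal Pk_1+\mathsf e)$, so the same ellipticity gives $\mathcal Bk_1\in C^\infty_sH^{11}$. Therefore $\mathsf e_1=\Ric'k_1+\mathsf e$ lies in $C_s^\infty H^{10}$, has compact support, and satisfies $\mathcal B\mathsf e_1=0$.

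Next we solve $\Ric'k_2=-\mathsf e_1$. Lemma \ref{lemsurj} solves the corresponding linearized constraints on $s=0$. Take zero linearized lapse and shift there, and choose their time derivatives so that $\mathcal Bk_2=0$ initially. Solve $\mathcal Pk_2=-\mathsf e_1$ with these data. By \eqref{back}, Hardy's inequality and the energy estimate, $\pa_{s,y}k_2\in C^j_sH^{10-j}$. The field $\mathcal Bk_2$ solves the homogeneous wave equation, with zero data by the constraints. So it vanishes.

Finally let $k_{\cdot\cdot}(s)$ denote the components of $k_1+k_2$ on the axis, and put
\[
W_0=-\chi\Big(\frac12\int_0^sk_{00}+k_{0j}y^j\Big),\qquad W_i=-\frac12\chi k_{ij}y^j .
\]
Then $k_1+k_2+\mathcal L_Wh$ vanishes on the axis. Let $\boldsymbol\Upsilon+\bk$ be the linearized variables at $h$ of $\chi\Upsilon+k_1+k_2+\mathcal L_Wh$. By \eqref{fermi}, $\chi\Upsilon$ contributes $O(|y|)$ to $\bk_q$ and $O(1)$ to $\bk_\pi$ near the axis, with a loss of one power of $|y|$ for each $\pa_y$. These terms lie in $X^1$.
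\end{proof}

We fix such a $\bk$, and let $J$ be convolution with a test function $\mathsf j$ of integral one. Put
\[
\tilde Y_1=(\delta^{-1}\ep M\bk^\ep,0,0),\qquad Y_1=J\tilde Y_1,\qquad Y_0(t)=Y_*+Y_1(t).
\]
By \eqref{decay}, $|M|\les\delta^2$. For functions vanishing at the origin, Hardy's inequality gives $\||y|^{-2}a\|_{L^2}\les\||y|^{-1}\pa a\|_{L^2}\les\|\pa^2a\|_{L^2}$. Scaling therefore yields, for $j\le4$ and every $l$,
\begin{equation}\label{Y1}
\|\pa_t^jY_1\|\les\delta\ep^{j+1/2},\qquad \|\pa_t^j\pa Y_1\|_{X^l}+\big\|\jx^{-1}|\pa_t^jY_1|_1\big\|_{L^2}\les\delta\ep^{j+3/2}.
\end{equation}

\begin{prop}\label{propres}
Let $R(t,\xi)=\HH'(t,\xi;Y_0)-\cJ\dot Y_0$. For $|\xi|\le\ep^{-1/4}$, $j\le2$, all $\alpha$ and all $\alpha'\ne0$,
\[
\|\pa_t^j\pa_x^\alpha R\|_{X^*}\les\ep^{j+5/4},\qquad \|\pa_t^j\pa_x^\alpha\pa_\xi^{\alpha'}R\|_{X^*}\les\ep^{j+3/2}.
\]
\end{prop}

\begin{proof}
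In the pointwise bounds below, and in those of Lemma \ref{lemmulti}, each $\pa_t$ gains a factor $\ep$ and $\pa_x$ loses nothing. The potential enters only through $\cV(\phi_*)$ and $\cV'(\phi_*)$, which are smooth and exponentially decaying by the equation of the star. So we give the argument for $j=0$, $\alpha=0$. The second estimate follows from Lemma \ref{lemmulti}. It remains to show that $\|R(t,0)\|_{X^*}\les\ep^{3/2}$.

Let $\bL=\HH''(t,0;0)$, $\bL_*=\HH_*''(0)$ and $Y_c=(\delta^{-1}M\boldsymbol\Upsilon,0,0)$. By Lemma \ref{lempoint},
\[
\cJ\pa_t\tilde Y_1=\bL\tilde Y_1+(\bL-\bL_*)Y_c
\]
for $x\ne0$. Both sides lie in $H^{-1}_{\rm loc}$, so the identity holds everywhere. Applying $J$, we obtain $R=R_1+R_2-R_3$, where
\begin{gather*}
R_1=\HH'(Y_0)-\HH'(Y_*)-\bL Y_1,\qquad R_3=[J,\bL](\tilde Y_1+Y_c),\\
R_2=\big(\HH'(Y_*)-\bL JY_c\big)-\big(\HH_*'(Y_*)-\bL_*JY_c\big).
\end{gather*}

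The first term equals $\int_0^1(\HH''(Y_*+\varsigma Y_1)-\HH''(0))Y_1\,d\varsigma$. Paired with $U$, it has density bounded by
\[
\big(\jx^{-1}+|(Y_1)_q|\big)|Y_1|_1|U|_1+|DY_1|^2|U_q| .
\]
By \eqref{sob} and \eqref{Y1}, the integral is $O(\ep^{3/2}\|U\|)$.

By \eqref{decay}, $|Y_*-JY_c|_1\les\jx^{-3}$. The nonlinear terms of $\HH'(Y_*)$ decay at the same rate. So the first bracket of $R_2$, paired with $U$, has density $O(\jx^{-3}|U|_1)$, as do its derivatives in $\hat\bh$. The second bracket is its value at $\hat\bh_*$. By \eqref{hhat}, $\|R_2\|_{X^*}\les\|\varrho^2\jx^{-3}\|_{L^2}\les\ep^{3/2}$.

For the last term we use
\[
[J,\bL]U=\int\mathsf j(\zeta)\big(\HH''(t,-\zeta;0)-\HH''(t,0;0)\big)U(\cdot-\zeta)\,d\zeta ,
\]
in which spatial derivatives of $U$ can be moved to $\mathsf j$ and the coefficients. Since $|Y_c|_1\les|x|^{-2}$ is locally integrable, \eqref{hhat} gives $\|R_3\|_{X^*}\les\ep(\|\tilde Y_1\|+\|\varrho\jx^{-2}\|_{L^2})\les\ep^{3/2}$.
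\end{proof}

The next lemma bounds the force on the body.

\begin{lem}\label{lemforce}
For admissible arguments, $|\langle\HH'(Y)-\cJ\dot Y_0,\cT_aY\rangle|\les\ep^2(1+|\xi|)$.
\end{lem}

\begin{proof}
For $a=4$ both terms vanish, so let $a\le3$. We integrate by parts and split the integral against $DY_*$ at $|x|=1/\ep$. By \eqref{Y1},
\[
|\langle\cJ\dot Y_1,\pa_aY\rangle|\les\int|D\dot Y_1||DY|\les\ep^{-1/2}\|D\dot Y_1\|_{L^6}+\ep^{1/2}\|D\dot Y_1\|_{L^2}\les\ep^2 .
\]
For the other term use \eqref{noether}. By Taylor's formula and Lemma \ref{lemmulti},
\[
\pa_\xi\HH(t,\xi;Y)=\pa_\xi\HH(t,0;Y_*)+O(\ep^2(1+|\xi|)).
\]
The matter part of $\pa_\xi\HH(t,0;Y_*)$ is $O(\ep^2)$ by \eqref{hhat} and exponential decay. The gravitational part has density $\mathsf b_1\cdot\pa\bh_q+\mathsf b_2\cdot\pa D\bh$, where $\mathsf b_1=O(\jx^{-4})$ and $\mathsf b_2=O(\jx^{-3})$ are smooth in $\hat\bh$. The region $|x|\ge1/\ep$ contributes $O(\ep^2)$.

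In $|x|\le1/\ep$, replace $\hat\bh$ by $\hat\bh_*$ in $\mathsf b_1,\mathsf b_2$. Replace also $\pa\bh_q$ by its linear Taylor term and $\pa D\bh$ by its value at $0$. The error is at most $C\int\ep\varrho^2\jx^{-4}\les\ep^2$. Now $\mathsf b_1$ is quadratic and $\mathsf b_2$ is linear in $D(Y_*)_G$, with even coefficients. So the remaining integrand is odd, and its integral vanishes.
\end{proof}

\section{Reduced Einstein Equations}

We decompose $Y=Y_0+w$ and write $\nu=w_\cN$. A subscript $0$ now denotes quantities computed from $\bg_0=\bh+\delta(Y_0)_G$ and $(\phi_*,P_*)$.

\subsection{Gauge Condition and Modulation Equations}

Every metric satisfies the identities
\begin{equation}\label{ADM}
\begin{split}
(\pa_t-\mathcal L_\beta)\ga&=-2NK,\\
(\pa_t-\mathcal L_\beta)K_{ij}&=-\nabla_i\nabla_jN+N\big(\Ric(\ga)_{ij}+\tau K_{ij}-2K_{il}K^l_j-\Ric_{ij}\big),
\end{split}
\end{equation}
and, by the Gauss and Codazzi equations and the variation formula for $\Delta_\ga$,
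\begin{equation}\label{Gdot}
\begin{split}
\pa_t\tau&=-\Delta_\ga N+\beta\cdot\pa\tau+N(|K|^2+\Ric_{nn}),\\
\pa_tV^i&=-\Delta_\ga\beta^i+\beta\cdot\pa V^i-2NK^{jl}\Gamma^i_{jl}+(2K^{ij}-\tau\ga^{ij})\pa_jN+N\ga^{ij}(\pa_j\tau-2\Ric_{nj}).
\end{split}
\end{equation}
Here $\Delta_\ga$ acts on each $\beta^i$ as a scalar. Given $F=(F^0,F^i)$, let $\cA\cN$ be the right side of \eqref{Gdot} with $\Ric$ replaced by $S$ and $(\pa\tau,\pa V)$ by $\pa F$. The linear operator $\cA$ depends on $Y_z$ and $F$.

Let $\mu=\Lambda\ep\langle\ep x\rangle^{-1}$, where $\Lambda$ is a large constant fixed in Lemma \ref{lemmult}. Our gauge is $\cG(\bg)=F$, where
\begin{equation}\label{gauge}
F=\cG(\bg_0)+\delta\sigma,\qquad \dot\sigma=-\mu^2\nu .
\end{equation}
Put $Z=\cG(\bg)-F$. The \emph{reduced system} for $(w,\sigma,\xi,\theta)$ consists of:
\begin{itemize}
\item the Klein--Gordon equation, and \eqref{ADM} with $\Ric_{ij}$ replaced by $S_{ij}-\nabla_{(i}Z_{j)}$, both written in the moving frame;
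\item the equations \eqref{gauge};
\item the conditions $\dot F-\dot\xi\cdot\pa F=\cA\cN$ and $\langle\dot\phi,\cT_a\phi_*\rangle_{L^2}=0$ for $a=1,\dots,4$.
\end{itemize}
The last conditions form a linear system for $(\nu,\la)$:
\begin{equation}\label{mod}
\begin{split}
(\cA+\mu^2)\nu+\dot\xi\cdot\big(\cG'(\bg_0)\pa Y_0+\pa\sigma\big)&=\delta^{-1}\big(\pa_t\cG(\bg_0)-\cA\cN_0\big),\\
\big\langle\la\cdot\cT\phi+\pa_P\HH(Y),\cT_a\phi_*\big\rangle_{L^2}&=0,
\end{split}
\end{equation}
where $\pa_t\cG(\bg_0)$ is taken at fixed $\xi$. We work in the region
\begin{equation}\label{B1}
\|w_z\|_{X^2}+\|\sigma\|_{H^2}<\ep^{3/4},\qquad|\xi|<\ep^{-1/4}.
\end{equation}

\begin{lem}\label{lemmult}
For $\Lambda$ large, \eqref{mod} has a unique solution $(\nu,\la)\in\dot H^1\times\R^4$ in the region \eqref{B1}. The inverse of this linear system is uniformly bounded on $\dot H^{-1}\times\R^4$, and
\begin{equation}\label{nu0}
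\|\nu\|+|\la|\les\|w_z\|+\|\sigma\|_{L^2}+\ep^{5/4}.
\end{equation}
\end{lem}

\begin{proof}
Write $\cA=-\Delta_\ga+\mathrm{diag}(S_{nn},0)+\cA_1$. Integrating by parts in the terms with $\pa F$, we get
\[
\Big|\int\nu\cdot\cA_1\nu\sqrt\ga\Big|\les\|(|K|+|F|)\nu\|_{L^2}\|\nu\|+\|S_{nj}\|_{L^{3/2}}\|\nu\|^2 .
\]
For the star, $K$, $\cG$ and $S_{nj}$ are $O(\delta^2)$ in Case 1 and vanish in Case 2. So $\|S_{nj}\|_{L^{3/2}}=o(1)$, and $|K|+|F|\le C\ep\langle\ep x\rangle^{-1}$ up to a function that is $o(1)$ in $L^3$. The right side is therefore at most $C\Lambda^{-1}\|\mu\nu\|_{L^2}\|\nu\|+o(1)\|\nu\|^2$, with $C$ independent of $\Lambda$.

In Case 1, $\|S_{nn}\|_{L^{3/2}}=o(1)$. In Case 2 the star satisfies $\Delta_{\ga_*}N_*=S_{nn}N_*$ by \eqref{Gdot}. Hence our $S_{nn}$ differs from $N_*^{-1}\Delta_\ga N_*$ by $o(1)$ in $L^{3/2}$, and
\[
\int\big(|\pa a|_\ga^2+N_*^{-1}(\Delta_\ga N_*)a^2\big)\sqrt\ga=\int N_*^2|\pa(a/N_*)|_\ga^2\sqrt\ga\ge c\|\pa a\|_{L^2}^2 .
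\]
In both cases $\cA+\mu^2$ is uniformly coercive on $\dot H^1$ for large $\Lambda$.

The coefficient of $\dot\xi$ in \eqref{mod} is $o(1)$ in $\dot H^{-1}$. Indeed $\|\cG'(\bg_0)\pa U\|_{\dot H^{-1}}\les\|U_G\|$, which settles Case 1. In Case 2 we use in addition $\cG'(\bg_*)\pa Y_*=\delta^{-1}\pa\cG(\bg_*)=0$. The coefficient of $\la$ in the second line of \eqref{mod} is close to the Gram matrix of the independent functions $\cT_a\phi_*$. So \eqref{mod} is a small perturbation of an invertible triangular system.

It remains to bound the inhomogeneous terms. After integration by parts, the density of $\langle\cA\cN,\psi\rangle$ has the two-factor structure used in Lemma \ref{lemmulti}, if $F$ is counted like $\pi$. The same H\"older estimates show that these terms are Lipschitz in $(w_z,\sigma)\in X\times L^2$. Now let $(w_z,\sigma)=0$. In the second line we then have $\pa_P\HH(Y_0)=R_P$. By \eqref{Gdot}, the derivative of $\cG$ along the Hamiltonian vector field equals $\cA\cN$ up to multiples of the constraints, with coefficients smooth in $q$. So the right side of the first line is $\cG'(\bg_0)$ applied to $(-R_\pi,R_\ga)\in L^2\times\dot H^{-1}$, plus such multiples of $R_\cN$. Its $\dot H^{-1}$ norm is $O(\|R\|_{X^*})$.
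\end{proof}

\subsection{Elliptic Estimates and Local Existence}

Let $(v,v')$ be either of the pairs
\[
\delta^{-1}\big(\ga-\ga_0,-2(K-K_0)\big),\qquad \big(\phi-\phi_*,P/\sqrt\ga-P_*/\sqrt{\ga_0}\big).
\]
Together they are equivalent to $w_z$ in each $X^j$, $j\le2$. The principal part of $\Ric(\ga)_{ij}+\nabla_{(i}V_{j)}$ is $-\frac12\Delta\ga_{ij}$. Subtracting the equations for $Y_0$, we find, with $\tilde\beta=\beta+\dot\xi$,
\begin{equation}\label{diff}
\dot v-\tilde\beta\cdot\pa v-Nv'=G_1,\qquad \dot v'-\tilde\beta\cdot\pa v'-N\ga^{ij}\pa_i\pa_jv=G_2,\qquad \ga^{ij}\pa_i\pa_j\nu=G_3 .
\end{equation}
The highest terms on the right are $\pa\nu$ in $G_1$, $\pa^2\nu$ and $\pa\sigma$ in $G_2$, and $\pa\sigma$ in $G_3$, with coefficients smooth in $q$ and $\la$. The other terms are residuals, multiples of $\la$, and terms that contain $w$ only through $(w_q,Dw)$, or in $G_1$ only through $(w_q,w_\phi)$. Where $w_q$ is the only small factor, it multiplies a function that is bounded in $L^3\cap L^\infty$ with its derivatives. We use $H^2\cdot H^j\subset H^j$, \eqref{nu0} and Proposition \ref{propres}, first in the third equation. This gives, for $j=0,1$,
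\begin{equation}\label{G}
\|G_3\|_{H^j}+\|\nu\|_{X^{j+1}}+\|\pa G_1\|_{H^j}+\|G_2\|_{H^j}\les\|w_z\|_{X^j}+\|\sigma\|_{H^{j+1}}+\ep^{5/4}.
\end{equation}
In particular $Y$ is admissible. For $j=2$ the left side is bounded in terms of $\|\sigma\|_{H^3}$, because $\cV'$ maps bounded sets of $H^2$ to bounded sets of $H^2$. By Hardy's inequality,
\begin{equation}\label{sigmadot}
\|\dot\sigma\|_{H^{j+1}}\les\ep\|\nu\|_{X^j}\quad(j\le2),\qquad \|\dot\sigma\|_{H^2}\les\ep\|\nu\|+\ep^2\|\nu\|_{X^1},\qquad\|\ddot\sigma\|_{L^2}\les\ep\|\dot\nu\| .
\end{equation}

\begin{lem}\label{lemell}
Let a solution of the reduced system, with $(w_z,\sigma)$ continuous in $X^2\times H^2$, satisfy \eqref{B1}. Then $\pa_t^jw$ is continuous in $X^{2-j}$ for $j\le2$, $\la\in C^2$, and
\begin{gather}
\sum_{j\le2}\big(\|\pa_t^jw\|_{X^{2-j}}+|\pa_t^j\la|\big)\les\|w_z\|_{X^2}+\|\sigma\|_{H^2}+\ep^{5/4}\les\ep^{3/4},\label{crude}\\
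\|\pa_t^j\nu\|+|\pa_t^j\la|\les\|\pa_t^jw_z\|+\ep^{5/4}\qquad(j=1,2),\label{nuj}\\
\|\dot w\|_{X^1}\les\|\ddot w\|+\|\dot w\|+\ep^{5/4},\qquad \|w\|_{X^2}\les\|\dot w\|_{X^1}+\|w\|+\|\sigma\|_{H^2}+\ep^{5/4}.\label{ell}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{nu0}, \eqref{diff} and \eqref{G}, the bound \eqref{crude} holds for $w$, $\la$ and $\dot w_z$.

Differentiate \eqref{mod} in time, and estimate the terms as in Lemma \ref{lemmulti}. The terms linear in $\dot w_z$ are $O(\|\dot w_z\|)$. Every other inhomogeneous term contains $R$ or a derivative of $R$, or $\dot\sigma$, or two factors of size $O(\ep^{3/4})$. Here a time derivative of $\bh$, $A$, $\chi$ or $Y_0$ counts as such a factor. These terms are $O(\ep^{5/4})$, so Lemma \ref{lemmult} gives \eqref{nuj} for $j=1$.

Differentiating \eqref{diff} in the same way, we find that $(\dot v,\dot v',\dot\nu)$ solves \eqref{diff} with new right sides. For these, \eqref{G} holds with $j=0$, with $\dot\nu$ in place of $\nu$, and with the bound $\|\dot w_z\|+\ep^{5/4}$. This gives \eqref{crude} for $\dot\nu$ and $\ddot w_z$. A second differentiation of \eqref{mod} now gives \eqref{nuj} for $j=2$ and completes \eqref{crude}. These steps use only two derivatives of $\cV$, and they also prove the continuity statements.

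For \eqref{ell}, insert $v'=N^{-1}(\dot v-\tilde\beta\cdot\pa v-G_1)$ into the term $\tilde\beta\cdot\pa v'$:
\[
(N\ga^{ij}-N^{-1}\tilde\beta^i\tilde\beta^j)\pa_i\pa_jv=\dot v'-G_2-\tilde\beta\cdot\pa\big(N^{-1}(\dot v-G_1)\big)+\big(\tilde\beta\cdot\pa(N^{-1}\tilde\beta^j)\big)\pa_jv .
\]
By \eqref{timelike} the operator on the left is uniformly elliptic, and its coefficients are uniformly Lipschitz. With \eqref{G} we obtain
\[
\|w\|_{X^{j+1}}\les\|\dot w\|_{X^j}+\|w\|_{X^j}+\|\sigma\|_{H^{j+1}}+\ep^{5/4},\qquad j=0,1 .
\]
This gives the second inequality of \eqref{ell}. The same argument for the differentiated system, with $j=0$, gives the first.
\end{proof}

\begin{lem}\label{lemlocal}
Suppose that initially $\|w_z\|_{X^2}+\|\sigma\|_{H^2}\le\ep^{4/5}$, $|\xi|\le\ep^{-1/5}$ and $\sigma\in H^3$. Then the reduced system has a unique local solution with $(w_z,\sigma)$ continuous in $X^2\times H^3$. For fixed $\ep,\delta$, its time of existence depends only on a bound for $\|\sigma\|_{H^3}$. If the constraints and $Z=0$ hold initially, then $Z\equiv0$ and \eqref{ham} holds.
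\end{lem}

\begin{proof}
We use the iteration of \cite{AM}. Given an iterate $(w_z,\sigma,\xi)$, solve \eqref{mod}. By the case $j=2$ of \eqref{G}, $\nu\in X^3$ and $\pa G_1,G_2\in H^2$. Also $G_1\in L^2$. Define the next iterate by the first two equations of \eqref{diff}, with frozen coefficients and right sides, and by integrating $\dot\sigma=-\mu^2\nu$ and $(\dot\xi,\dot\theta)=\la$.

The linear equations have the energy $\int|v'|^2+\ga^{ij}\pa_iv\cdot\pa_jv$, to which we add $\int|v|^2$ for the scalar field. Their coefficients have gradients in $H^2+W^{2,\infty}$, and $\dot\ga\in L^\infty$. The energy estimate can therefore be commuted with two derivatives. For a short time the iterates are bounded in $X^2\times H^3$ and stay in \eqref{B1}. On such sets $(\nu,\la)\in X^2\times\R^4$ and $(G_1,G_2)\in H^2\times H^1$ are Lipschitz functions of $(w_z,\sigma,\xi)\in X^1\times H^2\times\R^3$. So the iteration contracts in this weaker norm. The linear theory gives continuity of the limit in $X^2$.

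Let $E=\Ric(g)-S$ for the resulting spacetime. Comparing the reduced equations with \eqref{ADM} and \eqref{Gdot} gives
\[
E_{ij}=-\nabla_{(i}Z_{j)},\qquad E_{nn}=nZ^0,\qquad E_{ni}=\tfrac12(\pa_iZ^0-\ga_{ij}\,nZ^j).
\]
Let $\zeta$ be the one-form with $\zeta(n)=Z^0$ and $\zeta_i=-Z_i$. Then $E=\frac12\mathcal L_\zeta g$ up to terms linear in $\zeta$, with coefficients linear in the first derivatives of $g$. The Bianchi identity and the Klein--Gordon equation give $\mathrm{div}(E-\frac12g\tr E)=0$. This is a homogeneous wave equation for $\zeta\in C_tH^2\cap C_t^1H^1$. By Lemma \ref{lemell}, its first order coefficients are bounded and its zeroth order coefficients are bounded in $L^3+L^\infty$. Initially $Z=0$, so the constraints $E_{nn}+\ga^{ij}E_{ij}=0=E_{ni}$ give $nZ=0$. The energy estimate yields $Z\equiv0$, and hence $E\equiv0$.
\end{proof}

\section{Stability of Stable Stars along the Geodesic}

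\subsection{Positivity of the Energy}

For $U\in X$ we measure the failure of \eqref{lin} by
\[
d(U)=\|\cC'U_z\|_{\dot H^{-1}}+|Q'U|+\|\cG'U\|_{L^2}+\sum_a|\langle U_\phi,\cT_a\phi_*\rangle_{L^2}|+\|\mu U_\ga\|_{L^2},
\]
where the derivatives are taken at $(t,\xi,Y)$.

\begin{prop}\label{propcoer}
For admissible arguments and all $U\in X$ with $U_\cN=0$,
\[
c\|U\|^2\le\HH''(Y)[U,U]+Cd(U)^2 .
\]
\end{prop}

\begin{proof}
Write $(k,\varpi,v)=(U_\ga,U_\pi,U_\phi)$ and $\Gamma_j=\ga^{il}\pa_ik_{lj}-\frac12\pa_j\tr k$. Put
\[
\ell(U)=\|\mu k\|_{L^2}+\|\jx^{-2}k\|_{L^2}+\|\jx^{-1}v\|_{L^2}+o(1)\|U\| .
\]
This bounds $\|(|D\bh|+|DY|)k\|_{L^2}+\|\phi v\|_{L^2}$. The principal part of the linearized Ricci tensor of $\ga$ is $-\frac12\Delta k+\pa_{(i}\Gamma_{j)}$. Hence, up to $O(\|U\|\ell(U))$ and with norms taken in $\ga$,
\begin{align*}
\HH''[U,U]={}&\int\frac{4N}{\sqrt\ga}\Big(|\varpi|^2-\frac{(\tr\varpi)^2}2\Big)+N\sqrt\ga\Big(\frac{|\pa k|^2}4-\frac{|\pa\tr k|^2}8-\frac{|\Gamma|^2}2\Big)+2\varpi^{ij}\beta\cdot\pa k_{ij}\\
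&+\int\frac N{\sqrt\ga}|U_P|^2+N\sqrt\ga\big(|\pa_Av|^2+m^2|v|^2\big)+2\langle U_P,\beta\cdot\pa_Av-i\om\chi v\rangle .
\end{align*}
Up to $O(\ell(U))$ in $L^2$, we have $\cG'U=(\tr\varpi/\sqrt\ga,-\Gamma)$. The principal part of the linearized scalar curvature is $\mathrm{div}\,\Gamma-\frac12\Delta\tr k$. Testing the Hamiltonian component of $\cC'U$ with $\tr k$ therefore gives $\|\pa\tr k\|_{L^2}^2\les d(U)^2+\|U\|\ell(U)$. This controls the three negative terms.

The rest of the first integrand is at least $(N-|\beta|)(4|\varpi|^2/\sqrt\ga+\sqrt\ga|\pa k|^2/4)$. In the second integrand,
\[
|\beta\cdot\pa_Av-i\om\chi v|^2\le\big(|\beta|^2+\om^2\chi^2/m^2\big)\big(|\pa_Av|^2+m^2|v|^2\big).
\]
By \eqref{timelike} it is uniformly positive outside a fixed ball. Inside that ball the term with $\om$ is $O(\|U\|\ell(U))$. We conclude that
\begin{equation}\label{garding}
c\|U\|^2\le\HH''[U,U]+Cd(U)^2+C\big(\|\jx^{-2}k\|_{L^2}^2+\|\jx^{-1}v\|_{L^2}^2\big).
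\end{equation}
The last two terms are compact on $X$.

Let $\HH_\infty''$ be the Hessian of $\HH_*$ at the given star in Case 2, and at the flat soliton with $\delta=0$ in Case 1. It is positive on nonzero solutions of the corresponding conditions \eqref{lin}. In Case 2 this is the hypothesis. In Case 1 the form decouples. The matter part is covered by Lemma \ref{lemflat}. For the gravitational part the computation above is exact, and \eqref{lin} gives $\tr\varpi=0$, $\Gamma=0$ and $\tr k=0$.

Suppose that the proposition fails. Then there are parameters tending to the limit, admissible arguments, and vectors $U_l$ with $\|U_l\|=1$, $d_l(U_l)\to0$ and $\limsup\HH_l''[U_l,U_l]\le0$. We may assume $U_l\rightharpoonup U$. The operators $\HH_l'',\cC_l',Q_l',\cG_l'$ and $\mu_l$ are uniformly bounded, and they converge on test functions to the limit operators and to $0$. So they converge strongly. It follows that $U$ satisfies \eqref{lin}, that $d_l(U_l-U)\to0$, and that
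\[
\HH_l''[U_l,U_l]=\HH''_\infty[U,U]+\HH_l''[U_l-U,U_l-U]+o(1).
\]
By \eqref{garding}, the right side is at least $\HH''_\infty[U,U]+c\|U_l-U\|^2-o(1)$. Hence $U=0$ and $U_l\to0$, a contradiction.
\end{proof}

Apply Case 1 with $h=\eta_0$ and $Y=Y_*$, and let $\ep\to0$ with $U$ and a small $\delta$ fixed. This shows that the stars of Proposition \ref{propstar} are stable, and completes its proof.

Since $\HH$ is affine in $Y_\cN$, we have $\HH''[U,U]=\HH''[U_z,U_z]+2\langle\cC'U_z,U_\cN\rangle$. So for general $U\in X$ and $\mathsf d\ge0$,
\begin{equation}\label{coer}
d(U)\les\mathsf d,\quad \|U_\cN\|\les\|U_z\|+\mathsf d\qquad\Longrightarrow\qquad c\|U\|^2\le\HH''[U,U]+C\mathsf d^2 .
\end{equation}

\subsection{Bootstrap Assumptions and Energy Estimates}

For the rest of this section, take data satisfying the constraints and \eqref{data}. Put $\xi(0)=0$, $\theta(0)=0$, and define $\sigma(0)$ by $Z(0)=0$. Then $\|w_z(0)\|_{X^2}+\|\sigma(0)\|_{H^2}\les C_0\ep$. Assume that $\sigma(0)\in H^3$. We consider the solution of Lemma \ref{lemlocal} on an interval $[0,t_1]\subset[0,T/\ep]$ on which \eqref{B1} holds and
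\begin{equation}\label{B2}
\delta\|\dot Y\|_{X^1}\le\ep .
\end{equation}
Let $d_t=\pa_t+\dot\xi\cdot\pa_\xi$ be the time derivative along $\xi(t)$ with the argument $Y$ frozen. We denote by $C_1$ constants that may depend on $C_0$ and are nondecreasing in it.

\begin{prop}\label{prop0}
The quantity $e_0=\|w\|+\|\sigma\|_{L^2}+\ep|\xi|+\ep$ satisfies
\[
e_0+\|\sigma\|_{H^2}+\|\dot\phi\|_{L^2}+|\la|+|\dot\la|\le C_1\ep .
\]
\end{prop}

\begin{proof}
Consider the relative energy
\[
E_0=\HH(Y)-\HH(Y_0)-\langle\cJ\dot Y_0,w\rangle=\int_0^1(1-\varsigma)\HH''(Y_0+\varsigma w)[w,w]\,d\varsigma+\langle R,w\rangle .
\]
By \eqref{ham}, its gradient in $w$ is
\begin{equation}\label{weq}
\HH'(Y)-\cJ\dot Y_0=\HH'(Y)-\HH'(Y_0)+R=\cJ(\dot w-\la\cdot\cT Y).
\end{equation}
This annihilates $\dot w-\la\cdot\cT Y$. So $\dot E_0$ is the sum of $\la\cdot\langle\HH'(Y)-\cJ\dot Y_0,\cT Y\rangle$ and of the derivative at frozen $w$. By \eqref{nu0}, $|\la|\les e_0$. Lemma \ref{lemforce}, Lemma \ref{lemmulti}, \eqref{Y1} and Proposition \ref{propres} now give
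\[
|\dot E_0|\les|\la|\ep^2(1+|\xi|)+\ep\|w\|^2+\ep^{9/4}\|w\|\les\ep e_0^2 .
\]
Equation \eqref{weq} also shows that
\begin{equation}\label{weak}
\|\dot w_\ga\|_{L^2}+\|\dot\phi\|_{L^2}+\|\dot P\|_{H^{-1}}\les\|\cJ\dot w\|_{X^*}\les e_0 .
\end{equation}
Let $I=\|\sigma\|_{L^2}^2+\|\mu w_\ga\|_{L^2}^2+\ep^2|\xi|^2$. By \eqref{weak} and \eqref{sigmadot}, $|\dot I|\les\ep e_0^2$.

We next bound $d(w)$. We have $\cC(Y)-\cC(Y_0)=-R_\cN$ and $\cG(\bg)-\cG(\bg_0)=\delta\sigma$. The quantities $Q(Y)-Q(Y_0)$ and $\langle w_\phi,\cT_a\phi_*\rangle$ are constant, hence $O(C_0\ep)$. Linearizing these relations costs $O(\|w\|\|w\|_{X^1})=O(\ep^{3/2})$. So $d(w)\les I^{1/2}+(1+C_0)\ep$. Moreover
\[
E_0=\tfrac12\HH''(Y)[w,w]+O(\ep^{3/4}\|w\|^2+\ep^{5/4}\|w\|).
\]
By \eqref{nu0} and \eqref{coer},
\[
e_0(t)^2\les|E_0(t)|+I(t)+(1+C_0)^2\ep^2\les(1+C_0)^2\ep^2+\ep\int_0^te_0^2 .
\]
Since $\ep t\le T$, Gronwall's inequality gives $e_0\le C_1\ep$. The bound for $\|\sigma\|_{H^2}$ follows from \eqref{sigmadot}.

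Finally, $\pa_P\HH=NP/\sqrt\ga+\beta\cdot\pa_A\phi-i\om\chi\phi$. Differentiate the second line of \eqref{mod} in time, and move spatial derivatives from $\dot\phi$ to the other factors. This gives
\[
|\dot\la|\les\|\dot\phi\|_{L^2}+\|\dot P\|_{H^{-1}}+\|\dot q\|_{L^\infty}+\ep ,
\]
which is at most $C_1\ep$ by \eqref{weak} and \eqref{B2}.
\end{proof}

\subsection{Estimates of Higher Sobolev Norms}

We need an energy identity for solutions that are only continuous in $X$.

\begin{lem}\label{lemid}
Let $B(t)$ be a Lipschitz family of bounded symmetric forms on $X$. Let $\Xi(t)\in X^*$ be Lipschitz, $r(t)\in X$ bounded and measurable, and $U(t)\in X$ continuous. If $\cJ(\dot U-r)=BU+\Xi$ in distributions, then $E=\frac12B[U,U]+\langle\Xi,U\rangle$ satisfies
\[
\dot E=\tfrac12\dot B[U,U]+\langle\dot\Xi,U\rangle+\langle BU+\Xi,r\rangle .
\]
\end{lem}

\begin{proof}
If $a\in X$ and $\cJ a\in X^*$, then $a_\ga\in H^1$ and $\langle\cJ a,a\rangle=0$. Let a subscript $\rho$ denote mollification in time. It follows that $\langle(BU+\Xi)_\rho,\dot U_\rho-r_\rho\rangle=0$. By Friedrichs' commutator lemma, $(BU)_\rho-BU_\rho$ tends to $0$ in $H^1_{\rm loc}(dt;X^*)$. Its pairing with $\dot U_\rho$ thus tends to $0$ in distributions. The remaining terms give the identity in the limit.
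\end{proof}

\begin{prop}\label{prop12}
We have $\|\dot Y\|_{X^1}+\|\ddot Y\|\le C_1(C_0+\ep^{1/4})\ep$.
\end{prop}

\begin{proof}
Let $e_1=\|\dot Y\|+\ep^{5/4}$ and $e_2=\|\ddot Y\|+e_1$. By \eqref{Y1}, the time derivatives of $Y$ and $w$ differ by $O(\ep^{3/2})$. So Lemma \ref{lemell} gives
\[
|\dot\la|\les e_1,\qquad |\ddot\la|+\|\dot Y\|_{X^1}\les e_2\les\ep^{3/4},\qquad e_2(0)\les(C_0+\ep^{1/4})\ep .
\]
Put $B=\HH''(Y)+\la\cdot\cJ\cT$. By Lemma \ref{lemmulti}, \eqref{B2} and Proposition \ref{prop0},
\begin{equation}\label{Bdot}
\|\dot B\|\les\ep+\delta\|\dot Y\|_{X^1}+\|\dot\phi\|_{L^2}+|\dot\la|\le C_1\ep .
\end{equation}
Applying $\cT_a$ to \eqref{ham} gives $B\cT_aY=\cJ\cT_a\dot Y-\pa_{\xi_a}\HH'(Y)$. By \eqref{slow},
\begin{equation}\label{zero}
\|B\cT_aY\|_{X^*}\les e_1 .
\end{equation}
The first three derivatives of $\xi$ are $O(\ep^{3/4})$. Hence Lemma \ref{lemmulti} and \eqref{noether} give
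\begin{equation}\label{dt}
\|d_t\HH'\|_{X^*}\les\ep^{3/2},\qquad \|d_t^2\HH'\|_{X^*}+\|d_t^3\HH'\|_{X^*}+|\langle d_t\HH',\cT_aY\rangle|\les\ep^{9/4}.
\end{equation}

\emph{The first derivative.} The function $U=\dot Y$ solves the equation of Lemma \ref{lemid} with
\[
\Xi_1=d_t\HH'(Y),\qquad r_1=\dot\la\cdot\cT Y .
\]
We have $\|\dot\Xi_1\|_{X^*}\les\ep e_1$. By \eqref{Bdot}, \eqref{zero} and \eqref{dt}, the corresponding energy satisfies
\begin{equation}\label{E1}
|\dot E_1|\le C_1\ep e_1^2+C|\dot\la|(e_1^2+\ep^{9/4})\le C_1\ep e_1^2 .
\end{equation}
Here we used $|\dot\la|\le C_1\ep$ in the first product and $|\dot\la|\les e_1$ in the second.

\emph{The second derivative.} The function $U=\ddot Y$ solves the same equation with
\[
\Xi_2=\HH'''_\circ[\dot Y,\dot Y]+2(d_t\HH'')\dot Y+d_t^2\HH',\qquad r_2=\ddot\la\cdot\cT Y+2\dot\la\cdot\cT\dot Y+r' .
\]
Here $\HH'''_\circ$ is $\HH'''$ without its $\cW'''$ term. That term has been written as $\cJ r'$, and the only nonzero component of $r'$ is
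\[
r'_P=-N\sqrt\ga\,\pa_t[\cW''(\phi)]\dot\phi,\qquad \|r'\|\les\|\dot\phi\|_{L^4}^2\les e_1^2 .
\]
Thus $\Xi_2$ contains at most two derivatives of $\cW$ and is Lipschitz in time. Apart from $d_t^2\HH'$ and $d_t^3\HH'$, every term of $\Xi_2$ and $\dot\Xi_2$ carries a factor $\ep$ or $\delta\|\dot Y\|_{X^1}$ in \eqref{multi}. In these terms $\ddot Y$ occurs at most once, and we estimate it in $X$. So
\[
\|\Xi_2\|_{X^*}+\|\dot\Xi_2\|_{X^*}\les(\ep+\delta\|\dot Y\|_{X^1})e_2+\ep^{9/4}\les\ep e_2 .
\]
Using \eqref{zero} for the first term of $r_2$, we obtain
\begin{equation}\label{E2}
|\dot E_2|\le(C_1\ep+Ce_1)e_2^2 .
\end{equation}

\emph{Positivity.} We claim that $d(\pa_t^jY)\les\ep^{5/4}$ for $j=1,2$. We check the five terms of $d$ in order.
\begin{itemize}
\item The $\cN$ components of the differentiated equations read $\cC'\pa_t^jY_z=-(\Xi_j)_\cN$.
\item Conservation of charge gives $Q'\dot Y=0$ and $Q'\ddot Y=-Q''[\dot Y,\dot Y]$.
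\item Differentiating $\cG(\bg)-\cG(\bg_0)=\delta\sigma$ gives $\cG'\pa_t^jw=\pa_t^j\sigma+O(\ep^{3/2})$ in $L^2$, and \eqref{sigmadot} applies.
\item The products $\langle\pa_t^j\phi,\cT_a\phi_*\rangle$ vanish.
\item We have $\|\mu\dot Y_\ga\|_{L^2}\les\ep\|\dot w_\ga\|_{L^2}+\|\dot Y_1\|$ and $\|\mu\ddot Y_\ga\|_{L^2}\les\ep\|\cJ\ddot Y\|_{X^*}\les\ep e_1$.
\end{itemize}
This proves the claim. By \eqref{nuj}, \eqref{coer} and $|\la|=o(1)$,
\[
c\|\pa_t^jY\|^2-C\ep^{5/2}\le E_j\le C\big(\|\pa_t^jY\|^2+\ep^{5/2}\big),\qquad j=1,2 .
\]
Gronwall's inequality and \eqref{E1} now give $e_1\le C_1(C_0+\ep^{1/4})\ep$. We insert this into the coefficient in \eqref{E2}. A second application of Gronwall's inequality gives the same bound for $e_2$.
\end{proof}

\section{Proof of the Main Theorems}

Let $C_1$ be the constant of Proposition \ref{prop12}. We choose the parameters so that
\begin{equation}\label{choice}
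\delta\,C_1\,(C_0+\ep^{1/4})\le\tfrac12 .
\end{equation}
In Case 1, $C_0$ is given and we take $\delta_0$ small. In Case 2, $\delta$ is given and we take $C_0$ and $\ep_0$ small. This is possible because $C_1$ is nondecreasing in $C_0$.

Suppose first that $\sigma(0)\in H^3$. By \eqref{crude} and \eqref{choice}, the assumptions \eqref{B1} and \eqref{B2} hold strictly at $t=0$. As long as they hold, Propositions \ref{prop0} and \ref{prop12} and \eqref{ell} give
\begin{equation}\label{final}
\sum_{j\le2}\big(\|\pa_t^jw\|_{X^{2-j}}+|\pa_t^j\la|\big)+\|\sigma\|_{H^2}+\ep|\xi|\le C\ep,\qquad \delta\|\dot Y\|_{X^1}\le\frac\ep2 .
\end{equation}
For small $\ep_0$ this improves both assumptions and implies the smallness conditions of Lemma \ref{lemlocal}. By \eqref{sigmadot}, $\|\sigma\|_{H^3}$ stays bounded. Hence the solution extends to $[0,T/\ep]$ and satisfies \eqref{final} there.

The constant in \eqref{final} does not depend on $\|\sigma(0)\|_{H^3}$. By Theorem \ref{thmdata} below, general data are limits in $X^2$ of data that satisfy the constraints and have $\sigma(0)\in H^3$. We apply the above to these, having made our choices for $2C_0$. By \eqref{final} and Rellich's theorem, a subsequence of the solutions converges locally in $C^1$, and so do the curves $(\xi,\theta)$. The limit solves \eqref{EKG} with the given data. It satisfies the bounds of \eqref{final} for $j\le1$ at every time.

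It remains to leave the moving frame. We have $\bg-\bg_{\xi(t)}=\delta w_G(t,x-\xi(t))$, which gives (1). The scalar field is
\[
e^{i\om t\chi(\ep x)+i\theta(t)}(\phi_*+w_\phi)(t,x-\xi(t)),
\]
and similarly for $P$. The phase factor has bounded spatial derivatives, and $\phi_*,P_*$ are $O(e^{-c/\ep})$ where $\chi\ne1$. This gives (2). Statement (3) is contained in \eqref{final}. Theorems \ref{thm1} and \ref{thm2} are proved.

\section{Existence of Initial Data}

We solve the constraints by an elliptic ansatz with a finite dimensional correction, as in \cite{CS}. In this section $\cC'$ acts only on $(U_\ga,U_\pi)$. For $\psi=(\psi^0,\psi^i)\in\dot H^1$ put
\[
\cK\psi=\big(-\psi^0\ga,\ \sqrt\ga(\nabla^i\psi^j+\nabla^j\psi^i)\big).
\]
The principal part of $\langle\cC'\cK\psi,\psi\rangle$ is $\int(|\nabla\psi^0|^2+|\nabla_i\psi_j+\nabla_j\psi_i|^2)\sqrt\ga$. So $\cC'\cK$ is strongly elliptic, and integration by parts gives
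\begin{equation}\label{korn}
c\|\pa\psi\|_{L^2}^2\le\langle\cC'\cK\psi,\psi\rangle+C\|(|D\bh|+|DY|)\psi\|_{L^2}^2 .
\end{equation}
Multiplication by an $L^3$ function is compact from $\dot H^1$ to $L^2$.

\begin{lem}\label{lemsurj}
Let $\cC'$ be the linearized constraint operator at the data of $h$ on $s=0$, of a star, or of flat space. There are finitely many $U_l\in C_c^\infty(\R^3\setminus\{0\})$ such that every $G\in\dot H^{-1}$ equals $\cC'(\cK\psi+\sum c_lU_l)$ for some $\psi\in\dot H^1$ and $c_l\in\R$. If also $G\in H^j$, then $\pa\psi\in H^{j+1}$.
\end{lem}

\begin{proof}
By \eqref{korn}, $\cC'\cK:\dot H^1\to\dot H^{-1}$ is Fredholm. Test functions supported away from the origin are dense in $X$. So it suffices to show that $\psi\in\dot H^1$ and $\cC'^*\psi=0$ imply $\psi=0$. We use the argument of \cite{CO}, as does \cite{Yang}.

Such a $\psi$ is smooth by ellipticity. The equation expresses $\nabla_{(i}\psi_{j)}$ and $\nabla^2\psi^0-\ga\Delta\psi^0$ through lower order terms. Differentiating the first relation and permuting indices, we get, for some $\kappa'>0$,
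\[
|\pa^2\psi|\le C\jx^{-1-\kappa'}\big(|\pa\psi|+\jx^{-1}|\psi|\big).
\]
On $\{|x|>r\}$, Hardy's inequalities give
\[
\||x|^{-1}\psi\|_{L^2}+\|\pa\psi\|_{L^2}\le C\||x|\pa^2\psi\|_{L^2}\le Cr^{-\kappa'}\big(\||x|^{-1}\psi\|_{L^2}+\|\pa\psi\|_{L^2}\big).
\]
So $\psi=0$ for large $|x|$. Gronwall's inequality along lines shows that $\psi=0$ everywhere. The last statement is elliptic regularity.
\end{proof}

\begin{thm}\label{thmdata}
Consider Case 1 or Case 2, with $t=0$ and $\xi=0$. For every $w_z^\sharp$ with $\|w_z^\sharp\|_{X^2}\le\ep^{3/4}$ there is $U=(U_\ga,U_\pi)$ such that $Y_0+w_z^\sharp+U$ satisfies the constraints and
\[
\|U\|_{X^2}\les\|\cC(Y_0+w_z^\sharp)\|_{\dot H^{-1}\cap H^1}\les\|w_z^\sharp\|_{X^2}+\ep^{5/4}.
\]
If $w_z^\sharp\in C_c^\infty$, then $U\in X^3$.
\end{thm}

\begin{proof}
Let $U_l$ be given by Lemma \ref{lemsurj} for flat space in Case 1 and for the star in Case 2. Let $\hat U_l$ be given by it for $h$. The fields $\ep^{1/2}\hat U_l^\ep$ are bounded in every $X^j$. With $\cC'$ and $\cK$ taken at $Y_0$, consider
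\[
\mathcal S(\psi,c,\hat c)=\cC'\Big(\cK\psi+\sum c_lU_l+\sum\hat c_l\,\ep^{1/2}\hat U_l^\ep\Big)\in\dot H^{-1}.
\]
We claim that the adjoint $\mathcal S^*$ is uniformly bounded below.

If it is not, there are parameters tending to the limit and unit vectors $\psi_j\in\dot H^1$ with $\mathcal S^*\psi_j\to0$. Pass to weak limits of $\psi_j$ and of the rescaled unit vectors $\ep_j^{-1/2}\psi_j(\cdot/\ep_j)$. At the first scale, the coefficients converge locally to those of flat space or of the star. At the second scale, they converge to those of $h$ away from the origin. In both cases $q$ converges uniformly and $D\bg$ converges in $L^3$, by \eqref{sob} and \eqref{Y1}. So each weak limit annihilates the range described in Lemma \ref{lemsurj}, and is zero. By compactness, $\||DY_*|\psi_j\|_{L^2}$ and $\||D\bh|\psi_j\|_{L^2}$ tend to zero. Also $\|DY_1\|_{L^3}\to0$. Then \eqref{korn} gives $\psi_j\to0$, a contradiction.

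Thus $\mathcal S$ has a uniformly bounded right inverse. By elliptic regularity, this gives a uniformly bounded right inverse of $\cC'$ from $\dot H^{-1}\cap H^1$ to $X^2$. The map $\cC$ is uniformly Lipschitz from a neighborhood of $Y_0$ in $X^2$ to $\dot H^{-1}\cap H^1$, and so is its derivative in $(\ga,\pi)$. Moreover $\cC(Y_0)=R_\cN=O(\ep^{5/4})$. The contraction principle now gives $U$ and its bound.

If $w_z^\sharp\in C_c^\infty$, the corresponding $\psi$ solves an elliptic system $a(x,\psi)\pa^2\psi=b(x,\psi,\pa\psi)$. Since $\pa\psi\in H^2$, the right side lies in $H^2$. Hence $\pa\psi\in H^3$ and $U\in X^3$.
\end{proof}

Taking $w_z^\sharp=0$ gives data for which the left side of \eqref{data} is $O(\ep^{5/4})$. So for any $C_0>0$ and small $\ep$, condition \eqref{data} holds on a nonempty open set of solutions of the constraints.

Finally, let $Y_0+w_z$ satisfy the constraints and \eqref{data}, and take $w_z^\sharp\in C_c^\infty$ converging to $w_z$ in $X^2$. Then $\cC(Y_0+w_z^\sharp)\to0$, so $U\to0$. The corrected data converge to the given ones and have $\sigma(0)\in H^3$. This is the approximation used in Section 7.

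\end{document}
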